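# Non-Lipschitz minimizers of the two-phase Bernoulli problem with constant coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-phase Bernoulli functional with a different constant elliptic matrix in each phase. We show that its minimizers need not be Lipschitz in any dimension $d\ge 7$, whatever the Bernoulli constants. In high dimensions every Hölder exponent in $(0,1)$ occurs. In dimension three, by contrast, all minimizers are $C^{0,1/2}$, whatever the matrices. The examples are built from two one-phase minimizers with a common unbounded Bernoulli weight. Minimality is proved by explicit calibrations that can be checked by hand.

## 1. Introduction

Snelson and Teixeira [SnT] study Bernoulli problems in which rough coefficients or an unbounded weight make the gradient blow up. They name free transmission problems as an application. There the coefficients jump across the free boundary itself. The basic model is

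$$
J(v;D)=\int_D A_+\nabla v^+\!\cdot\nabla v^+ + A_-\nabla v^-\!\cdot\nabla v^- +\lambda_+1_{\{v>0\}}+\lambda_-1_{\{v<0\}},
$$

where $A_\pm$ are constant symmetric positive definite matrices and $\lambda_\pm\in\mathbb R$. A function $u$ is a *minimizer* in $D$ if $J(u;D)\le J(v;D)$ for all $v\in u+H^1_0(D)$. It is a *strict minimizer* if equality forces $v=u$.

All the data are now constant. Can the gradient of a minimizer still blow up?

**Previous results.**

- If $A_+=A_-$, minimizers are Lipschitz in every dimension, by the monotonicity formula of Alt, Caffarelli and Friedman [ACF].
- Amaral and Teixeira [AT] proved Hölder continuity in general, with exponent tending to $1$ as $A_+-A_-\to0$. They raised the possibility that, even for constant matrices, "Lipschitz estimates may not be valid for local minima".
- Caffarelli, De Silva and Savin [CDS] proved Lipschitz continuity for problems with two different operators in dimension two.
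- Soave and Terracini [SoT] proved an anisotropic monotonicity formula. It gives a Hölder exponent below $1$ that depends on the matrices.
- Without minimality, Lipschitz bounds are known to fail. For $d\ge3$, homogeneous functions of degree less than one can solve different equations in complementary cones [CDS]. For the related Bellman equation, Fernández-Real [FR] has found solutions with non-Lipschitz Hessians.

I have not consulted the full text of [FR], and I claim no novelty for non-Lipschitz solutions of the Euler–Lagrange equations. Since $J$ is not convex, such solutions need not be minimizers. To my knowledge, the question for minimizers was open in every dimension $d\ge3$.

**New results.** For integers $k\ge6$ put

$$\alpha_k=\min\Big\{\frac{4k}{(k-2)^2},\ 128\Big(\frac{32}{k}\Big)^{k/2-2}\Big\}.$$

**Theorem 1.** *There is $\varepsilon_0>0$ with the following property. Suppose that either*

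*(a) $d\ge7$ and $1-\varepsilon_0<\alpha<1$, or*

*(b) $d\ge 2k$ and $\alpha_k\le\alpha<1$ for some $k\ge6$.*

*Then there are positive diagonal matrices $A_\pm$ and a sign-changing $\alpha$-homogeneous function $U$ on $\mathbb R^d$ such that:*

1. *For $\lambda_\pm=0$, $U$ is a strict minimizer in every ball.*
2. *For every $\lambda_+,\lambda_-\in\mathbb R$ there are $M,\sigma>0$ and a strict minimizer $u$ in $B_1$ with $u(z)=MU(z)+O(|z|^{\alpha+\sigma})$.*

*These minimizers are not $C^{0,\gamma}$ at the origin for any $\gamma>\alpha$.*

So the Alt–Caffarelli–Friedman Lipschitz theorem fails for two different matrices from dimension seven on. In case (a) it fails along a whole $(d-7)$-plane. By (b), any Hölder exponent valid for all pairs of matrices must decay superexponentially with the dimension.

**Theorem 2.** *Let $d=3$. For all $A_\pm$ there is $\gamma>1/2$ such that every minimizer of $J$ is locally $C^{0,\gamma}$.*

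Since $\alpha_{12}=0.48$, Theorem 2 is false for $d\geq 24$. I do not decide whether minimizers are Lipschitz for $3\le d\le6$.

**Method.** Suppose two functions with complementary supports minimize one-phase Bernoulli functionals with the same positive weight $\varphi$. Then their difference minimizes $J$ with $\lambda_\pm=0$, and the weight disappears from the problem. We may therefore use $\varphi\approx|z|^{2\alpha-2}$, an unbounded jump of the kind studied in [SnT]. We may also choose $\varphi$ freely away from the interface.

In $\mathbb R^7$ we start from the two one-phase cones with $O(3)\times O(4)$ symmetry. These are not among the cones proved minimizing for constant weight in [DJ, FTW], and the freedom in $\varphi$ lets us avoid that question. Seven is the first dimension in which nonflat minimizing one-phase cones exist [DJ, O].

Our calibration combines the vector-field proof of Hardy's inequality with a subcalibration in the spirit of [DP]. Section 5 follows the scheme of [CHS]. Section 6 uses a translation argument from [SV].

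## 2. An energy inequality for one phase

For a positive definite $A$ write $\langle\xi,\zeta\rangle_A=A^{-1}\xi\cdot\zeta$ and $|\xi|_A^2=\langle\xi,\xi\rangle_A$. Thus $|A\nabla v|_A^2=A\nabla v\cdot\nabla v$.

**Lemma 3.** *Let $d\ge5$, and let a $C^2$ hypersurface $\Gamma$ divide $B_1\setminus\{0\}$ into open sets $\Omega$ and $\Omega'$. Suppose that:*

- *$u\in C^2(\overline\Omega\setminus\{0\})$ is positive and solves $\operatorname{div}(A\nabla u)=0$ in $\Omega$, and vanishes on $\Gamma$;*
- *$P\in L^2(B_1;\mathbb R^d)$ satisfies $\operatorname{div}P\ge|P|_A^2$ in distributions;*
- *$Z$ is a locally Lipschitz field on $\overline{\Omega'}\setminus\{0\}$, with $Z=A\nabla u$ on $\Gamma$ and $\operatorname{div}Z\le\langle P,Z\rangle_A$ a.e.;*
- *$u$, $|z||\nabla u|$, $|z||Z|$ and $|z|^2\operatorname{div}Z$ are bounded.*

*Extend $u$ by zero and put $Y=A\nabla u+uP$. Then every nonnegative $v\in u+H_0^1(B_1)$ satisfies*

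$$
\int_{B_1}\big(|A\nabla v|_A^2-|A\nabla u|_A^2\big)\ \ge\ \int_{\Omega\cap\{v=0\}}|Y|_A^2-\int_{\Omega'\cap\{v>0\}}|Z|_A^2. \tag{1}
$$

*Proof.* For $\phi\in C_c^\infty(B_1)$ we have $\int\phi^2|P|_A^2\le-2\int\phi P\cdot\nabla\phi$. Hence $\|\phi P\|_2\le C\|\nabla\phi\|_2$ and

$$\int|A\nabla\phi+\phi P|_A^2\le\int|A\nabla\phi|_A^2. \tag{2}$$

By density both inequalities hold on $H^1_0(B_1)$.

The field equal to $A\nabla u$ in $\Omega$ and to $Z$ in $\Omega'$ is locally Lipschitz away from $0$. Both it and its divergence lie in $L^2$. Since a point has zero capacity,

$$\int_\Omega A\nabla u\cdot\nabla\phi=-\int_{\Omega'}(Z\cdot\nabla\phi+\phi\operatorname{div}Z)\qquad\text{for all }\phi\in H_0^1(B_1). \tag{3}$$

Take $\phi=v-u$, which is nonnegative in $\Omega'$, and put $X=A\nabla\phi+\phi P$. By (2) and (3), the left side of (1) is

$$\int|A\nabla\phi|_A^2+2\int_\Omega A\nabla u\cdot\nabla\phi\ \ge\ \int_\Omega|X|_A^2+\int_{\Omega'}\big(|X|_A^2-2\langle Z,X\rangle_A\big).$$

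We have $X=-Y$ a.e. on $\Omega\cap\{v=0\}$ and $X=0$ a.e. on $\Omega'\cap\{v=0\}$. On the rest of $\Omega'$ the last integrand is at least $-|Z|_A^2$. ∎

No symmetry of the competitor $v$ is assumed.

## 3. Cones and a criterion for minimality

### 3.1. Homogeneous solutions

Let $k,m\ge3$, $0<\alpha\le1$ and $n=\alpha+k-2$. Denote by $S$ and $T$ the norms of the two components of a point of $\mathbb R^k\times\mathbb R^m$. The function

$$H=S^\alpha f(w),\qquad w=T^2/S^2,$$

is harmonic in $\{S>0\}$ when

$$4w(1+w)f''+\big(2m+(4-2\alpha-2n)w\big)f'+\alpha nf=0. \tag{4}$$

We take the solution $f=f_{k,m}={}_2F_1(-\tfrac\alpha2,-\tfrac n2;\tfrac m2;-w)$, which has $f(0)=1$. Euler's integral formula gives

$$p(w):=-f'(w)=\frac{\alpha n}{2m}\int_0^1(1+w\tau)^{n/2-1}\,d\mu(\tau), \tag{5}$$

where $\mu$ is the probability measure proportional to $\tau^{-\alpha/2}(1-\tau)^{(m+\alpha)/2-1}d\tau$.

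In particular $p\ge c/(1+w)$. So $f$ has exactly one positive zero $w_0$. It is simple and depends continuously on $\alpha$. On $\{w=w_0\}$ we have

$$|\nabla H|=gS^{\alpha-1},\qquad g^2=4w_0(1+w_0)p(w_0)^2 .$$

Now let $d=k+m$, and write $z=(x,y)\in\mathbb R^k\times\mathbb R^m$, $s=|x|$, $t=|y|$. Put

$$\Omega_+=\{s>t\},\qquad\Omega_-=\{s<t\},\qquad\Gamma=\{s=t>0\},\qquad r=\frac{\min(s,t)}{\max(s,t)}.$$

Let $(w_+,g_+)$ and $(w_-,g_-)$ be the values of $(w_0,g)$ for $f_{k,m}$ and $f_{m,k}$ respectively. Define

$$
\begin{aligned}
A_+&=\operatorname{diag}(I_k,\,w_+^{-1}I_m),& U_+&=g_+^{-1}s^\alpha f_{k,m}(w_+t^2/s^2),\\
A_-&=\operatorname{diag}(w_-^{-1}I_k,\,I_m),& U_-&=g_-^{-1}t^\alpha f_{m,k}(w_-s^2/t^2).
\end{aligned}
$$

We call this the *$(k,m,\alpha)$-cone*. The function $U_+$ is smooth on $K_+=\{t\le2s\}\setminus\{0\}$, and $U_-$ is smooth on $K_-=\{s\le2t\}\setminus\{0\}$. Each $U_\pm$ solves $\operatorname{div}(A_\pm\nabla U_\pm)=0$, is positive exactly in $\Omega_\pm$, and vanishes exactly on $\Gamma$. On $\Gamma$,

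$$A_+\nabla U_+\cdot\nabla U_+=s^{2\alpha-2}=A_-\nabla U_-\cdot\nabla U_- .$$

Set $U=\pm U_\pm$ on $\overline{\Omega_\pm}$.

### 3.2. Strict calibrations

We abbreviate the subscripts $A_\pm$ to $\pm$, and put $\mathcal A=\{\frac12\le|z|\le1\}$.

A *strict calibration* of the cone consists, for each sign, of a $(-1)$-homogeneous field $P_\pm\in L^2_{\rm loc}(\mathbb R^d)$ and an $(\alpha-1)$-homogeneous field $Z_\pm$ on $\overline{\Omega_\mp}\setminus\{0\}$. With $Y_\pm=A_\pm\nabla U_\pm+U_\pm P_\pm$, we require the following for some $c>0$.

- **(C1)** $\operatorname{div}P_\pm\ge|P_\pm|_\pm^2$ in distributions on $\mathbb R^d$.
- **(C2)** $Z_\pm=A_\pm\nabla U_\pm$ on $\Gamma$, and $\operatorname{div}Z_\pm-\langle P_\pm,Z_\pm\rangle_\pm\le-c$ a.e. in $\Omega_\mp\cap\mathcal A$.
- **(C3)** $|Y_\pm|^2_\pm-|Z_\mp|^2_\mp\ge c(1-r)$ in $\Omega_\pm\cap\mathcal A$.
- **(C4)** Near $\Gamma$, the fields are smooth up to $\Gamma$ from each side on which they are defined, and the normal component of $P_\pm$ does not jump. On $\mathcal A$, the field $Z_\pm$ is Lipschitz, $P_\pm$ is bounded in $\Omega_\pm$, and $P^x_\pm\cdot Z^x_\pm$ and $P^y_\pm\cdot Z^y_\pm$ are bounded in $\Omega_\mp$.

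Here superscripts denote the components in $\mathbb R^k$ and $\mathbb R^m$.

The next proposition says that every solution close to a strictly calibrated cone is a minimizer, even if its homogeneity is different.

**Proposition 4.** *Suppose the $(k,m,\alpha)$-cone has a strict calibration. Then there is $\varepsilon>0$ with the following property. Let $\tilde A_\pm$ be matrices of the form $\operatorname{diag}(aI_k,a'I_m)$, let $\tilde\alpha\in(0,1]$, and let $u_\pm\in C^2(K_\pm\cap\overline{B_1})$ satisfy*

$$|\tilde A_\pm-A_\pm|+|\tilde\alpha-\alpha|+|\lambda_\pm|+\sup_{0<R\le1}\big\|R^{-\tilde\alpha}u_\pm(R\,\cdot)-U_\pm\big\|_{C^2(K_\pm\cap\mathcal A)}\le\varepsilon. \tag{6}$$

*Suppose $u_+$ and $u_-$ have the same zero set $\tilde\Gamma$, and*

$$
\begin{gathered}
\operatorname{div}(\tilde A_\pm\nabla u_\pm)=0\quad\text{in }\tilde\Omega_\pm:=\{u_\pm>0\},\\
\tilde A_+\nabla u_+\cdot\nabla u_+-\lambda_+=\tilde A_-\nabla u_-\cdot\nabla u_--\lambda_-\quad\text{on }\tilde\Gamma.
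\end{gathered}\tag{7}
$$

*Then the function $u$ equal to $\pm u_\pm$ on $\tilde\Omega_\pm$ is a strict minimizer in $B_1$ for the data $\tilde A_\pm,\lambda_\pm$.*

*Proof.* For small $\varepsilon$, $\tilde\Gamma$ is a $C^2$ graph over $\Gamma$, and $\tilde\Omega_\pm$ are its two sides. Norms and products of fields with a tilde refer to the matrices $\tilde A_\pm$.

*Step 1: the perturbed fields.* Extend $Z_\pm$ smoothly and homogeneously to a thin conical neighbourhood $N$ of $\Gamma$. Since $\nabla U_\pm\neq0$ on $\Gamma$, (C2) lets us write

$$Z_\pm=A_\pm\nabla U_\pm+U_\pm Q_\pm\quad\text{in }N,$$

with $Q_\pm$ smooth and $(-1)$-homogeneous. Let $\chi$ be a $0$-homogeneous cutoff supported in $N$ and equal to $1$ near $\Gamma$. Set

$$\tilde P_\pm=\vartheta P_\pm,\qquad \tilde Y_\pm=\tilde A_\pm\nabla u_\pm+u_\pm\tilde P_\pm,$$

$$\tilde Z_\pm=\chi(\tilde A_\pm\nabla u_\pm+u_\pm Q_\pm)+(1-\chi)|z|^{\tilde\alpha-\alpha}Z_\pm .$$

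Here $\vartheta=1-O(\varepsilon)$ is chosen so that $\vartheta\tilde A_\pm^{-1}\le A_\pm^{-1}$. Then $\operatorname{div}\tilde P_\pm\ge|\tilde P_\pm|_\pm^2$, and $\tilde Z_\pm=\tilde A_\pm\nabla u_\pm$ on $\tilde\Gamma$.

*Step 2: the inequalities persist.* We claim that for small $\varepsilon$,

$$\operatorname{div}\tilde Z_\pm\le\langle\tilde P_\pm,\tilde Z_\pm\rangle_\pm\quad\text{a.e. in }\tilde\Omega_\mp, \tag{8}$$

$$|\tilde Y_\pm|_\pm^2>\lambda_\pm\quad\text{and}\quad \tilde D_\pm:=|\tilde Y_\pm|_\pm^2-\lambda_\pm-|\tilde Z_\mp|_\mp^2+\lambda_\mp>0\quad\text{in }\tilde\Omega_\pm. \tag{9}$$

The construction commutes with the rescaling in (6), which multiplies $\lambda_\pm$ by $R^{2-2\tilde\alpha}\le1$. So it suffices to work on $\mathcal A$. There, as $\varepsilon\to0$, we have $\tilde Z_\pm\to Z_\pm$ in the Lipschitz norm. By (C4), also $\tilde Y_\pm\to Y_\pm$ uniformly on $\Omega_\pm\cup N$, and $\langle\tilde P_\pm,\tilde Z_\pm\rangle_\pm\to\langle P_\pm,Z_\pm\rangle_\pm$ uniformly on $\Omega_\mp\cup N$.

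On $\Gamma$ we have $\langle P_\pm,Z_\pm\rangle_\pm=P_\pm\cdot\nabla U_\pm$, which involves only the normal component of $P_\pm$. This quantity is therefore continuous across $\Gamma$. So the inequality in (C2) holds, with $c/2$, slightly beyond $\Gamma$, and (8) follows.

The first inequality in (9) holds because $|Y_\pm|_\pm$ is bounded below. Away from $\Gamma$ this follows from (C3), and near $\Gamma$ from $\nabla U_\pm\ne0$.

Suppose the second inequality fails, say for the sign $+$. Then there are $\varepsilon_j\to0$ and points $z_j\in\tilde\Omega_+\cap\mathcal A$ with $z_j\to z_*$ and $\tilde D_+(z_j)\le0$. By (C3), $z_*\in\Gamma$. Near $\Gamma$ write

$$\tilde D_+=\tilde G+u_+\big(2\tilde P_+\cdot\nabla u_++u_+|\tilde P_+|_+^2\big),$$

$$\tilde G=|\tilde A_+\nabla u_+|_+^2-\lambda_+-|\tilde Z_-|_-^2+\lambda_- .$$

By (7), $\tilde G$ vanishes on $\tilde\Gamma$, as does $u_+$. Moreover $\tilde G\to G:=|A_+\nabla U_+|_+^2-|Z_-|_-^2$ in $C^1$. Apply the mean value theorem along a short spherical arc, normal to $\Gamma$, from $\tilde\Gamma$ to $z_j$. This gives

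$$\frac{\tilde D_+(z_j)}{u_+(z_j)}\longrightarrow\Big(\frac{\partial_\nu G}{\partial_\nu U_+}+2P_+\cdot\nabla U_+\Big)(z_*).$$

The right side is also the limit at $z_*$ of $(|Y_+|_+^2-|Z_-|_-^2)/U_+$, which is positive by (C3). This is a contradiction.

*Step 3: minimality.* Let $v\in u+H_0^1(B_1)$. Apply Lemma 3 to $v^+$ and to $v^-$, and add the volume terms. We obtain

$$J(v)-J(u)\ge\sum_\pm\Big(\int_{\tilde\Omega_\pm\cap\{v=0\}}\big(|\tilde Y_\pm|_\pm^2-\lambda_\pm\big)+\int_{\tilde\Omega_\pm\cap\{\pm v<0\}}\tilde D_\pm\Big)\ge0 .$$

If $J(v)=J(u)$, then (9) gives $\pm v>0$ a.e. in $\tilde\Omega_\pm$. So $\phi_\pm=v^\pm-u^\pm$ vanishes in $\tilde\Omega_\mp$. By (3),

$$0=J(v)-J(u)=\sum_\pm\int\tilde A_\pm\nabla\phi_\pm\cdot\nabla\phi_\pm .$$

Hence $v=u$. ∎

## 4. Construction of the calibrations

Divergences and the products $\langle\cdot,\cdot\rangle_A$ are invariant under linear changes of variables, provided the fields transform as vectors. So we treat each phase in its own isotropic coordinates. These are $(x,\sqrt{w_+}\,y)$ for $U_+$ and $(y,\sqrt{w_-}\,x)$ for $U_-$.

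In these coordinates the matrix is the identity and the function is $H/g$, of type $(k,m)$ or $(m,k)$. We construct $P$, $Z$ and $Y=\nabla H+HP$ for $H$. The fields $Y$ and $Z$ are then divided by $g$.

Let $R=\sqrt{S^2+T^2}$, and let $e_S,e_T,e_R$ be the gradients of $S,T,R$. Put

$$b=1/w_0,\qquad E=1-r^2 .$$

We call $\{w<w_0\}$ the *inside* and $\{w>w_0\}$ the *outside*.

- Inside, $r=\sqrt b\,T/S$ and $\max(s,t)=S$.
- Outside, $r=S/(\sqrt b\,T)$ and $\max(s,t)=\sqrt b\,T$.

The field $P_0=(k-2)e_S/S$ satisfies $\operatorname{div}P_0=|P_0|^2$. We record two computations involving it.

First, $|\nabla H+HP_0|^2=S^{2\alpha-2}F(w)$, where

$$F=(nf+2wp)^2+4wp^2,\qquad F(0)=n^2,\qquad F(w_0)=g^2.$$

Differentiating and using (4) gives

$$F'=2nf\,\big[(4-k)p+2wp'\big]-4p^2(m-1-\alpha w). \tag{10}$$

Second, for a function $\psi$ with $\psi(1)=1$, define outside

$$Z_\psi=\frac{g}{\sqrt{1+b}}\,(\sqrt b\,T)^{\alpha-1}\big(r\,e_S-\sqrt b\,\psi(r)\,e_T\big).$$

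Then $Z_\psi=\nabla H$ on $\Gamma$. Moreover $\operatorname{div}Z_\psi-P_0\cdot Z_\psi$ equals a positive constant times

$$T^{\alpha-2}\Big[2+b\big(r\psi'-(m-2+\alpha)\psi\big)\Big]. \tag{11}$$

Each field $P$ below is piecewise $W^{1,1}_{\rm loc}$, with no jump in its normal component. So (C1) can be checked pointwise on each side. The remaining parts of (C4) are immediate from the formulas: $re_S$ is smooth, and the factor $r$ cancels the singularity of $P_0$.

### 4.1. High dimensions

**Proposition 5.** *If $k\ge6$ and $\alpha_k\le\alpha<1$, the $(k,k,\alpha)$-cone has a strict calibration.*

*Proof.* We first show that

$$w_0\le(k-2)/2. \tag{12}$$

By (5), $p\ge\alpha(k-2)/(2k)$. This gives (12) when $\alpha\ge4k/(k-2)^2$.

Suppose instead that $1>\alpha\ge128(32/k)^{k/2-2}$, so that $k>32$. The normalizing integral of $\mu$ is at most $2$, and hence $\mu([\frac14,\frac12])\ge2^{-k/2}/8$. For $w\ge k/4$, formula (5) gives

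$$p(w)\ge\frac\alpha4\cdot\frac{2^{-k/2}}8\Big(\frac k{16}\Big)^{k/2-2}=\frac{\alpha}{128}\Big(\frac k{32}\Big)^{k/2-2}\ge1 .$$

So $w_0\le k/4+1$, and (12) holds again.

For both phases take $P=P_0$ and $Z=Z_\psi$ with $\psi\equiv1$. By (12), the bracket in (11) is at most $-b\alpha$. This proves (C2). Also, outside,

$$|Z|^2\le g^2\max(s,t)^{2\alpha-2}. \tag{13}$$

By (5), $2wp'\le(n-2)\frac w{1+w}p$. On $[0,w_0]$ the bracket in (10) is therefore at most $p\,(4-k+\alpha w)/(1+w)$. This is nonpositive, since $w_0\le(k-2)/2\le k-4$. Hence $F'<0$ on $[0,w_0]$, and inside

$$|Y|^2\ge g^2\max(s,t)^{2\alpha-2}(1+cE). \tag{14}$$

Combining (14) for one phase with (13) for the other gives (C3). ∎

**Remark.** By Lemma 3, (13) and (14), the function $H1_{\{w<w_0\}}$ minimizes $\int|\nabla v|^2+\varphi1_{\{v>0\}}$ with $\varphi=g^2\max(S,\sqrt b\,T)^{2\alpha-2}$. This weight lies in $L^q_{\rm weak}$, where $\alpha=1-d/(2q)$. So each phase is a one-phase minimizer whose free boundary passes through a point of infinite jump, with exactly the growth allowed by [SnT, Theorem 2].

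### 4.2. Dimension seven

**Proposition 6.** *The $(3,4,1)$-cone has a strict calibration.*

*Proof.* We construct fields that satisfy (C1), (C2), (C4) and the following bounds.

| Type | Lower bound for $\lvert Y\rvert^2/g^2$ inside | Upper bound for $\lvert Z\rvert^2/g^2$ outside |
|---|---|---|
| $(4,3)$ | $1+cE+(1-r)^2$ | $1+\frac13E^2$ |
| $(3,4)$ | $1+\frac1{25}E+\frac25E^2$ | $1+(1-r)^2$ |

The inside of one phase is the outside of the other, so these bounds give (C3).

**Type $(4,3)$.** Here $n=3$, and $\mu$ has mean $1/5$. By (5), $p\ge\frac12$ and $0<p'\le\frac1{20}$. Thus $f$ is concave, and for $w>0$,

$$1-\frac w2-\frac{w^2}{40}\le f(w)<1-\frac w2 .$$

In particular $1.8<w_0<2$, so $b>\frac12$.

Take $P=P_0=2e_S/S$ outside and $P=P_0+e_R/R$ inside. The added field is tangent to $\Gamma$. Inside, $\operatorname{div}P=4/S^2+5/R^2=|P|^2$. So (C1) holds.

*Outside.* Take $Z=Z_\psi$ with $\psi=1+E/(2b)$. The bracket in (11) equals $1-2b<0$, which gives (C2). Also

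$$\frac{|Z|^2}{g^2}=\frac{r^2+b\psi^2}{1+b}=1+\frac{E^2}{4b(1+b)}\le1+\frac{E^2}3 .$$

*Inside.* Since $(\nabla H+HP_0)\cdot e_R=3H/R$, we have

$$|Y|^2=F(w)+\frac{7f^2}{1+w}.$$

By (10), on $[0,w_0]$,

$$F'=12wfp'-4p^2(2-w)\le-(2-w)(1-0.3w). \tag{15}$$

Integrating over $[0,1.8]$ gives $g^2\le9-1.5912<7.5$.

Next integrate (15) over $[w,w_0]$, using $1-0.3w\ge0.4$ and $w_0-w=w_0E$. This gives

$$F(w)-g^2\ge0.4(2-w_0)w_0E+0.2\,w_0^2E^2\ge cE+0.6(1-r)^2 .$$

By concavity, $f\ge1-w/w_0=E$. Also $1+w\le1+2r^2\le(1+r)^2$. Hence $7f^2/(1+w)\ge7(1-r)^2$. Altogether

$$|Y|^2\ge g^2+cE+7.6(1-r)^2 .$$

Since $g^2<7.5$, this gives the bound in the table.

**Type $(3,4)$.** Here $f=1-w/4$. So $H=S-T^2/(4S)$, $w_0=4$ and $g^2=5$. Put $\kappa=\sqrt5-1$, so that $\kappa^2+2\kappa=4$. Take

$$P=\nabla\log\big(SR(R+S)\big)\ \text{ inside},\qquad P=\frac{2e_S-\kappa e_T}{T}\ \text{ outside}.$$

The function

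$$\frac1{R(R+S)}=\int_S^\infty(\xi^2+T^2)^{-3/2}d\xi$$

is harmonic on $(0,\infty)\times\mathbb R^4$. Dividing it by $S$ gives a harmonic function on $(\mathbb R^3\setminus\{0\})\times\mathbb R^4$. Hence $\operatorname{div}P=|P|^2$ inside. Outside we have $S\le T/2$, so

$$\operatorname{div}P=\frac4{ST}-\frac{2\kappa}{T^2}\ge\frac{8-2\kappa}{T^2}=|P|^2 .$$

On $\Gamma=\{T=2S\}$, both expressions for $P$ have scalar product $(3+\sqrt5)/(2S)$ with the normal vector $2e_S-e_T$. So (C1) holds.

*Inside.* We have $H=SE$ and $\nabla H=(2-E)e_S-re_T$. Put $\rho=R/S\le\sqrt5$. Then $SP=c_1e_S+c_2e_R$, where

$$c_1=1+\frac1{1+\rho}>1.3,\qquad c_2=\frac1\rho+\frac1{1+\rho}>0.75 .$$

Using $e_S\cdot e_R=1/\rho$ and $\nabla H\cdot e_R=E/\rho$, we find

$$|Y|^2=5+(4c_1-5)E+\Big[(c_1-1)^2+c_2^2+\frac{2c_2(1+c_1)}\rho\Big]E^2\ge5+\frac E5+2E^2 .$$

*Outside.* Put $\delta=1-r$ and $\psi=\sqrt{1+8\delta+\delta^2}$. Take $Z=Z_\psi=2re_S-\psi e_T$. Then $|Z|^2=5(1+\delta^2)$, as required. Since $r=2S/T$,

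$$T(\operatorname{div}Z-P\cdot Z)=12-4r+r\frac{d\psi}{dr}-(3+\kappa)\psi .$$

We have $\psi\,d\psi/dr=-(4+\delta)$ and $3+\kappa>4.23$. After multiplying by $\psi$, we see that (C2) follows from

$$(8+4\delta)\psi<8.23+30.84\,\delta+3.23\,\delta^2\qquad(0\le\delta\le1).$$

The square of the right side minus the square of the left side is

$$3.7329-68.3736\,\delta+412.2714\,\delta^2+7.2264\,\delta^3-5.5671\,\delta^4\ \ge\ 3.7-69\delta+412\delta^2 .$$

The last quadratic is positive, because $69^2<4\cdot3.7\cdot412$. ∎

## 5. Nonzero Bernoulli constants, and the proof of Theorem 1

When $\alpha<1$, the constants $\lambda_\pm$ are of lower order at the origin. This lets us perturb the cone while keeping its singularity.

**Proposition 7.** *Fix a $(k,m,\alpha)$-cone with $\alpha<1$. There is $\sigma>0$ such that, for all small $\lambda_\pm$, problem (7) with $\tilde A_\pm=A_\pm$ has a solution $u_\pm\in C^2(K_\pm\cap\overline{B_1})$ with a common zero set, and*

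$$\big\|R^{-\alpha}u_\pm(R\,\cdot)-U_\pm\big\|_{C^2(K_\pm\cap\mathcal A)}\le C|\lambda_+-\lambda_-|R^\sigma\qquad(0<R\le1).$$

*Proof.* All functions in this proof are $O(k)\times O(m)$-invariant. For functions on $\overline{\Omega_\pm}$ or on $\Gamma$, restricted to $0<|z|\le2$, let $C^{j}_\beta$ be the space with norm

$$\sup_{0<R\le2}R^{-\beta}\|h(R\,\cdot)\|_{C^{j,1/2}},$$

where the Hölder norm is taken on the part of the cone lying in $\mathcal A$. Invariant functions on $\Gamma$ depend only on $|z|$, and we regard them as radial functions on $\mathbb R^d$. We take $\beta=\alpha+\sigma$, with $\sigma\in(0,2-2\alpha]$ to be chosen. Write $L_\pm=\operatorname{div}(A_\pm\nabla\,\cdot)$.

*Step 1: the nonlinear map.* For small $\eta\in C^2_\sigma(\Gamma)$, the map $\Psi(x,y)=(e^{\eta}x,y)$ is a diffeomorphism away from $0$. For $v_\pm\in C^2_\beta(\Omega_\pm)$ vanishing on $\Gamma$, put $u_\pm=(U_\pm+v_\pm)\circ\Psi^{-1}$. Define

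$$\mathcal F(\eta,v_+,v_-)=\Big((L_+u_+)\circ\Psi,\ (L_-u_-)\circ\Psi,\ \big(|A_+\nabla u_+|_+^2-|A_-\nabla u_-|_-^2\big)\circ\Psi\big|_\Gamma\Big).$$

By the chain rule, the components are rational expressions in the first and second derivatives of $\Psi$ and $U_\pm+v_\pm$. Also $\mathcal F(0)=0$. So $\mathcal F$ is a $C^1$ map from a neighbourhood of $0$ into

$$C^0_{\beta-2}(\Omega_+)\times C^0_{\beta-2}(\Omega_-)\times C^1_{2\alpha-2+\sigma}(\Gamma).$$

The last space contains the constants, because $2\alpha-2+\sigma\le0$.

*Step 2: the linearization.* Put $W_\pm=v_\pm-\eta\,x\cdot\nabla_xU_\pm$. The first two components of $D\mathcal F(0)$ are $L_\pm W_\pm$. The third is

$$2A_+\nabla U_+\cdot\nabla W_+-2A_-\nabla U_-\cdot\nabla W_-+c_0|z|^{2\alpha-2}\eta$$

for some constant $c_0$.

On $\Gamma$ we have $x\cdot\nabla_xU_\pm=\pm a_\pm|z|^\alpha$ with $a_\pm>0$. So the function $V$ equal to $\mp W_\pm/a_\pm$ on $\Omega_\pm$ is continuous across $\Gamma$, where it equals $\eta|z|^\alpha$. Conversely, every continuous, piecewise $C^2_\beta$ function $V$ arises from a unique $(\eta,v_+,v_-)$.

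In each phase, pass to polar coordinates in its isotropic variables. The angular variable ranges over a smooth domain $\Sigma_\pm\subset\mathbb S^{d-1}$. Let $\tau$ be the logarithm of the radius, shifted in each phase so that $\tau=\log|z|$ on $\Gamma$. The vector $A_\pm\nabla U_\pm$ becomes an inward normal.

Surjectivity of $D\mathcal F(0)$ now amounts to solving, with $V$ continuous across $\Gamma$,

$$
\begin{aligned}
V_{\tau\tau}+(d-2)V_\tau+\Delta_{\Sigma_\pm}V&=h&&\text{in }\mathbb R\times\Sigma_\pm,\\
\kappa_+\partial_{\nu_+}V+\kappa_-\partial_{\nu_-}V+\kappa_0V&=h_\Gamma&&\text{on }\Gamma .
\end{aligned}\tag{16}
$$

Here $\nu_\pm$ are the outer normals of $\Sigma_\pm$, and $\kappa_\pm>0$ and $\kappa_0\in\mathbb R$ are constants. We have extended the data to all $\tau$ so that they vanish for large $\tau$. Thus $h\in e^{\beta\tau}C^{0,1/2}$ on each side, and $h_\Gamma\in e^{\beta\tau}C^{1,1/2}$. We need $V\in e^{\beta\tau}C^{2,1/2}$ on each side.

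*Step 3: solving (16).* By subtracting a function that vanishes on $\Gamma$ and has suitable normal derivatives, we may assume $h_\Gamma=0$.

Give $\Sigma_\pm$ the surface measure multiplied by $\kappa_\pm/|\partial\Sigma_\pm|$. Consider invariant functions $\phi$ on $\Sigma_+\sqcup\Sigma_-$ with a common boundary value $\phi_\Gamma$. The form $\int|\nabla\phi|^2+\kappa_0\phi_\Gamma^2$ is closed and bounded below. It defines a self-adjoint operator with compact resolvent, whose natural boundary condition is the one in (16). Let $\mu_i\to\infty$ be its eigenvalues.

Choose $\sigma$ so that $\beta$ is not the real part of a root of $\zeta^2+(d-2)\zeta=\mu_i$ for any $i$. This excludes only a discrete set. Then $\partial_\tau^2+(d-2)\partial_\tau-\mu_i$ has a fundamental solution $G_i$ with

$$(1+|\mu_i|)^{1/2}|G_i(\tau)|+|G_i'(\tau)|\le Ce^{\beta\tau-c|\tau|}.$$

The constants are independent of $i$. Indeed, for large $i$ we have $G_i=-(2\ell_i)^{-1}e^{-(d-2)\tau/2-\ell_i|\tau|}$, where $\ell_i^2=\mu_i+(d-2)^2/4$.

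Expand $h$ in eigenfunctions and convolve the $i$-th coefficient with $G_i$. By Minkowski's inequality, this gives a weak solution whose $H^1$ norm on each slab $[\tau,\tau+1]$ is $O(e^{\beta\tau})$.

Finally we use the local Schauder estimate for transmission problems [LU, Ch. 3]. If the interface is smooth and the coefficients are smooth on each side, it bounds the piecewise $C^{2,1/2}$ norm of a weak solution by its $H^1$ norm and the piecewise $C^{0,1/2}$ norm of the right side on a larger set. Applied on each slab, it gives the required bound on $V$. So $D\mathcal F(0)$ is onto.

*Step 4: conclusion.* By the Lyusternik–Graves theorem, the equation $\mathcal F=(0,0,\lambda_+-\lambda_-)$ has a solution of norm $O(|\lambda_+-\lambda_-|)$ when $\lambda_\pm$ are small. Extend $v_\pm$ to a conical neighbourhood of $K_\pm$, with comparable norm. Then $u_\pm$ satisfy the stated estimate. By $C^1$ closeness to $U_\pm$, both vanish exactly on $\Psi(\Gamma)$, and (7) holds. ∎

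**Proof of Theorem 1.** First let $d=7$ in case (a) and $d=2k$ in case (b).

In case (b), take the $(k,k,\alpha)$-cone. It has a strict calibration by Proposition 5, and we apply Proposition 4 to it.

In case (a), apply Proposition 4 to the $(3,4,1)$-cone, using Proposition 6, and let $\varepsilon$ be the resulting constant. The $(3,4,\alpha)$-cone depends continuously on $\alpha$. So for $\alpha$ close to $1$ it satisfies (6) with $\varepsilon/2$ and $\lambda_\pm=0$.

In both cases $U$ is a strict minimizer in $B_1$ for $\lambda_\pm=0$. By scaling and restriction, it is one in every ball.

Now let $\lambda_\pm$ be arbitrary. For large $M$, Proposition 7 gives a solution with constants $\lambda_\pm/M^2$ that satisfies (6). It is a strict minimizer by Proposition 4. Multiplying it by $M$ gives the function $u$ in part 2.

For larger $d$, extend the functions to be independent of the extra variables, and extend $A_\pm$ by an identity block. Strict minimality is preserved. Indeed, we may discard the nonnegative energy of a competitor in the extra directions and compare slice by slice. ∎

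## 6. Dimension three

Write $J_0$ for $J$ with $\lambda_\pm=0$. We use two standard facts.

First, minimizers with $|\lambda_\pm|\le1$ are quasi-minima of $\int(|\nabla v|^2+1)$. So they satisfy Caccioppoli and interior Hölder estimates in terms of their oscillation, with constants depending only on $A_\pm$ [GG].

Second, a locally uniform limit of minimizers with $\lambda_\pm\to0$ minimizes $J_0$ locally. This follows from weak lower semicontinuity of $J_0$, by gluing competitors across a shell of small energy.

**Lemma 8.** *If $u$ minimizes $J_0$ in every ball of $\mathbb R^3$ and $|u(z)|\le C(1+|z|)^{1/2}$, then $u$ is constant.*

*Proof.* The Caccioppoli inequality gives $\int_{B_\rho}|\nabla u|^2\le C\rho^2$ for $\rho\ge1$. Let $\eta_R$ equal $1$ on $B_R$, equal $2-\log|z|/\log R$ on $B_{R^2}\setminus B_R$, and vanish elsewhere. Summing over dyadic annuli gives

$$\int|\nabla u|^2|\nabla\eta_R|^2\le C/\log R .$$

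Fix $h\in\mathbb R^3$. For large $R$ put $u_{\pm h}=u\circ(\mathrm{id}\pm\eta_Rh)^{-1}$. All energies below are taken on $B_{R^2}$. After a change of variables the terms linear in $h$ cancel, so

$$J_0(u_h)+J_0(u_{-h})-2J_0(u)\le C|h|^2/\log R .$$

By minimality, $J_0(u_{-h})\ge J_0(u)$ and $J_0(\min(u,u_h))\ge J_0(u)$. We also have the identity

$$J_0(\max(u,u_h))+J_0(\min(u,u_h))=J_0(u)+J_0(u_h).$$

Hence $J_0(\max(u,u_h))\le J_0(u)+o(1)$ as $R\to\infty$.

On any fixed ball, $\max(u,u_h)$ equals $\bar u:=\max(u,u(\cdot-h))$ for large $R$. So $\bar u$ minimizes $J_0$ in every ball. Otherwise a fixed gain in energy would contradict the minimality of $u$.

Let $O$ be a component of $\{u>0\}$. Both $u$ and $\bar u$ solve $\operatorname{div}(A_+\nabla\,\cdot)=0$ in $O$. By the strong maximum principle, $u(\cdot-h)-u$ is either positive throughout $O$ or nonpositive throughout $O$. Since $h$ is arbitrary, no directional derivative of $u$ takes both signs in $O$.

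Thus $\nabla u$ has a fixed direction in $O$, and the equation makes $u$ affine there. Since $u=0$ on $\partial O$, either $u$ is constant on $\mathbb R^3$, or $O$ is a half-space on which $u$ grows linearly. The growth bound excludes the second case. The same argument applies to $\{u<0\}$. ∎

**Proof of Theorem 2.** By scaling, it suffices to find $\gamma>\frac12$ and $C$ such that $\operatorname{osc}_{B_\rho}u\le C\rho^\gamma$ for $\rho\le1$, for all minimizers in $B_1$ with $\operatorname{osc}_{B_1}u\le1$ and $|\lambda_\pm|\le1$.

Suppose this fails, and put $\gamma_j=\frac12+\frac1j$ for $j\ge2$. Then there are such minimizers $u_j$ and radii $\rho_j$ with $\rho_j^{-\gamma_j}\operatorname{osc}_{B_{\rho_j}}u_j\ge j$. Choose $r_j\in[\rho_j,1]$ maximizing $\rho^{-\gamma_j}\operatorname{osc}_{B_\rho}u_j$, and let $\omega_j=\operatorname{osc}_{B_{r_j}}u_j$. Then $jr_j\le\omega_j\le1$.

The functions $v_j=u_j(r_j\,\cdot)/\omega_j$ are minimizers with Bernoulli constants of size at most $j^{-2}$. They satisfy

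$$\operatorname{osc}_{B_1}v_j=1,\qquad\operatorname{osc}_{B_R}v_j\le R^{\gamma_j}\quad(1\le R\le1/r_j).$$

If $v_j(0)$ is bounded along a subsequence, a further subsequence converges to a nonconstant function that contradicts Lemma 8. Otherwise, along a subsequence, $v_j$ eventually has a fixed sign on each ball. Then a subsequence of $v_j-v_j(0)$ converges to a nonconstant entire solution of a constant-coefficient elliptic equation with sublinear growth. This contradicts Liouville's theorem. ∎

## References

- **[ACF]** H. W. Alt, L. Caffarelli, A. Friedman, *Variational problems with two phases and their free boundaries*, Trans. Amer. Math. Soc. 282 (1984).
- **[AT]** M. Amaral, E. Teixeira, *Free transmission problems*, Comm. Math. Phys. 337 (2015); arXiv:1510.01263.
- **[CDS]** L. Caffarelli, D. De Silva, O. Savin, *Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D*, Arch. Ration. Mech. Anal. 228 (2018); arXiv:1604.04499.
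- **[CHS]** L. Caffarelli, R. Hardt, L. Simon, *Minimal surfaces with isolated singularities*, Manuscripta Math. 48 (1984).
- **[DJ]** D. De Silva, D. Jerison, *A singular energy minimizing free boundary*, J. Reine Angew. Math. 635 (2009).
- **[DP]** G. De Philippis, E. Paolini, *A short proof of the minimality of Simons cone*, Rend. Sem. Mat. Univ. Padova 121 (2009).
- **[FR]** X. Fernández-Real, *Bellman equations with sub-Lipschitz Hessians*, arXiv:2607.11618.
- **[FTW]** B. Firester, R. Tsiamis, Y. Wang, *Area-minimizing capillary cones*, arXiv:2601.18794.
- **[GG]** M. Giaquinta, E. Giusti, *Quasi-minima*, Ann. Inst. H. Poincaré Anal. Non Linéaire 1 (1984).
- **[LU]** O. Ladyzhenskaya, N. Ural'tseva, *Linear and Quasilinear Elliptic Equations*, Academic Press, 1968.
- **[O]** OpenAI, *The critical dimension for one-phase Bernoulli minimizers*, preprint, 2026, github.com/openai/math.
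- **[SnT]** S. Snelson, E. Teixeira, *On the Bernoulli problem with unbounded jumps*, arXiv:2210.11494.
- **[SoT]** N. Soave, S. Terracini, *An anisotropic monotonicity formula, with applications to some segregation problems*, arXiv:2004.08853.
- **[SV]** O. Savin, E. Valdinoci, *Some monotonicity results for minimizers in the calculus of variations*, J. Funct. Anal. 264 (2013).
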